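# Vanishing cycles and monodromy on algebraic surfaces with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson asked which simple closed curves on a smooth curve $C$ in an algebraic surface $X$ are vanishing cycles of nodal degenerations in its linear system. For sufficiently ample systems the answer was known when $X$ is simply connected. We give a topological answer for every smooth projective surface and every 5-jet ample line bundle. The answer takes a closed form when $\pi_1X$ is virtually polycyclic and the genus is large. We also prove that, in large genus, the monodromy group has finite index in the mapping class group if and only if $\pi_1X$ is finite.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface and put $\pi=\pi_1X$. A line bundle $L$ is *$k$-jet ample* if $H^0(L)\to\bigoplus L/\mathfrak m_{x_i}^{k_i}L$ is onto whenever the points $x_i$ are distinct and $\sum k_i\le k+1$. **Throughout, $L$ is 5-jet ample.** This holds for any product of five very ample bundles, and for all large powers of an ample bundle.

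Let $\mathcal U\subset|L|$ be the set of smooth curves, and let $C\in\mathcal U$ have genus $g$. The *monodromy group* $\Gamma$ is the image of $\pi_1\mathcal U\to\mathrm{Mod}(C)$. A *vanishing cycle* is a simple closed curve on $C$ that is contracted along some path in $\mathcal U$ tending to a curve with one node. Let $\Delta$ be the set of vanishing cycles. Donaldson [Do] asked for a description of $\Delta$.

### Previous results

The problem was solved for toric surfaces by Crétois–Lang [CL], Salter [Sa] and Calderon–Salter [CS1], and for complete intersections by Banerjee–Salter [BS1]. The best general result is due to Banerjee–Salter [BS2]. They assume that $\pi=1$ and that $L$ is the product of a 6-jet ample bundle and a very ample bundle. They prove that $\Gamma$ is then the stabilizer of an $r$-spin structure, and that $\Delta$ is the set of nonseparating curves of winding number zero.

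For $\pi\ne1$, Banerjee [Ba1] showed that $\Gamma$ has infinite index if $b_1(X)>0$ or if $\pi$ is infinite and torsion-free. He asked whether high powers of an ample bundle have monodromy of finite index [Ba1, Question 1]; this remained open for nontrivial finite $\pi$. In [Ba2] he proved, for arbitrary $\pi$ and high powers of a very ample bundle, that $\Gamma$ has Zariski dense orbits on character varieties of semisimple groups. These results do not determine $\Delta$ or $\Gamma$.

### New results

Write $C_s$ for the zero set of a section $s$ of $L$. Adjunction identifies the tangent line at a smooth point of $C_s$ with the fibre of $(K_X\otimes L)^{-1}$, continuously in $s$. Let $Y$ be the complement of the zero section of this bundle, and put $G=\pi_1Y$. Writing $UC$ for the unit tangent bundle, we obtain homomorphisms
$$\mu:\pi_1C\to\pi,\qquad \nu:\pi_1UC\to G .$$
Both are onto by the Lefschetz theorem, and $\Gamma$ preserves both up to conjugation. The class $z$ of the fibre is central. In $G$ it generates $\ker(G\to\pi)\cong\mathbb Z/r$, where $r\ge0$ is given by
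$$r\mathbb Z=\langle c_1(K_X\otimes L),\pi_2X\rangle .$$

Call a simple closed curve $c\subset C$ *null* if it is null-homotopic in $X$. If $c$ is null and oriented, its tangent lift $\hat c$ satisfies $\nu(\hat c)=z^{\phi(c)}$ for a unique *winding number* $\phi(c)\in\mathbb Z/r$. Two curves are *dual* if they meet transversally in exactly one point. Let $\mathcal N$ be the graph whose vertices are the isotopy classes of nonseparating null curves and whose edges join dual curves.

**Theorem A.** *For every $X$, the vanishing cycles lie in a single component $\mathcal N_0$ of $\mathcal N$, and*
$$\Delta=\{c\in\mathcal N_0:\ \phi(c)=0\}.$$

Thus $\nu$ and any one vanishing cycle determine $\Delta$, and hence $\Gamma$.

Let $h=h(\pi)$ be the least integer such that every homomorphism to $\pi$ from the fundamental group of a genus $h$ surface with one boundary component is trivial on some embedded one-holed torus. We show in §6 that $h<\infty$ if $\pi$ is virtually polycyclic, for instance finite or abelian.

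**Theorem B.** *Suppose $h<\infty$ and $g\ge2h+1$. Then $c$ is a vanishing cycle if and only if $c$ is nonseparating and null, $\phi(c)=0$, and $\pi_1(C\setminus c)\to\pi$ is onto.*

Theorem B applies to every 5-jet ample bundle on every surface of Kodaira dimension zero. For $\pi=1$, together with [CS1], it gives the theorem of [BS2] under a weaker hypothesis, since theirs implies 7-jet ampleness.

Let $M\le\mathrm{Mod}(C)$ be the stabilizer of the conjugacy class of $\nu$.

**Theorem C.** *If $h<\infty$ and $g$ is large in terms of $\pi$, then $\Gamma$ is generated by $[M,M]$ and the twist about one vanishing cycle. In particular $\Gamma$ is normal in $M$ and $M/\Gamma$ is abelian.*

**Theorem D.** *If $\pi$ is infinite, then $\Gamma$ has infinite index in $\mathrm{Mod}(C)$. If $\pi$ is finite and $g$ is large in terms of $|\pi|$, then $\Gamma$ has finite index.*

Theorem D answers Banerjee's question for all surfaces. I do not know whether the closed form in Theorem B holds for arbitrary $\pi$.

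### Method

We follow the idea Calderon [Ca] used for strata of abelian differentials. A winding number bounds the monodromy from above, and Euclid's algorithm, performed on curves by Dehn twists, produces the missing twists from known ones. Here the winding number is replaced by the $G$-valued invariant $\nu$. From Salter [Sa] and Calderon–Salter [CS2] we take two devices: pushing a curve of winding number $\pm1$, and travelling along chains of genus two subsurfaces.

The main new step is Theorem 4, which says that $\Gamma$ contains every such push that $\nu$ allows. It is proved by sliding a marked point along curves with a triple point.

## 2. Tools

Curves on a topological surface are simple and closed. Subsurfaces are compact and connected, with nonempty boundary. A *$k$-piece* is a subsurface of genus $k$ with one boundary component, and a *torus* is a 1-piece. A subsurface is *null* if $\mu$ is trivial on it. Joining disjoint null pieces by a band gives a null piece. A null curve is *admissible* if $\phi=0$, and is a *unit curve* if $\phi=\pm1$. Twists about admissible curves preserve $\nu$.

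### 2.1. Winding numbers

If $R$ is a null subsurface, then $R\to X$ is null-homotopic. So $R$ has a framing $\xi$ with $\nu\circ\xi_*$ trivial, and the integer winding numbers of $\xi$ reduce to $\phi$. Here $\xi_*:\pi_1R\to\pi_1UR$ is induced by the section $\xi$.

Inside a coordinate ball of $X$ we always take $\xi$ to be the Hamiltonian field $s_v\partial_u-s_u\partial_v$. The model $uv=\varepsilon$ shows that the small vanishing cycle near a node has $\xi$-winding number zero. Hence vanishing cycles are admissible.

**Lemma 1.**

(a) *A null curve dual to a unit curve $e$ can be given any winding number by twisting about $e$.*

(b) *Every framed 2-piece contains a nonseparating curve of winding number $\pm1$.*

(c) *Nonseparating curves in two disjoint null pieces have a common null dual.*

(d) *Let $e,e'$ be dual oriented null curves with $\phi(e)=\phi(e')$. In the torus they span, the curve $c$ of class $[e']-[e]$ is admissible and dual to $e$, and $T_c^{\pm1}(e)=e'$.*

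*Proof.* For dual curves, $\phi(T_a^kb)=\phi(b)\pm k\phi(a)$. This gives (a) and (d). By the same formula, alternately twisting two dual curves about each other runs Euclid's algorithm on their integer winding numbers. So each of two disjoint tori in a 2-piece contains a nonseparating curve of winding number $0$. These two curves and their band sum bound a pair of pants. By Poincaré–Hopf the band sum has winding number $\pm1$, which proves (b). For (c), take a band sum of duals chosen in the two pieces. ∎

### 2.2. Pushing

Let $e$ be a nonseparating curve in $A$, where $A$ is $C$ or a subsurface. Cut $A$ along $e$ and cap one of the two sides with a disc $D$. Call the result $A_e$. Dragging $D$ around $A_e$ and regluing gives a homomorphism
$$\mathrm{Push}:\pi_1UA_e\to\mathrm{Mod}(A).$$
If $e$ is a unit curve, we always cap a side for which $\partial D$ has $\phi=1$. Then $\nu$ extends to $\pi_1UA_e$. The *label* of a loop is its image under $\nu$. We use three properties.

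**(P1)** $\mathrm{Push}(z)=T_e^{\pm1}$, and $f\,\mathrm{Push}(\gamma)f^{-1}=\mathrm{Push}(f_*\gamma)$ if $f$ is supported away from $e$.

**(P2)** Pushes act transitively on simple arcs from a given point of $\partial D$ to a given point of $\partial A_e$: drag $D$ in along one arc and out along the other. In particular they act transitively on the duals of $e$.

**(P3)** Let $e$ be a unit curve, and use a base point that is not moved by the dragging. Following the dragging isotopy shows that $\mathrm{Push}(\gamma)$ changes the label of a loop only by inserting $\nu(\gamma)^{\pm1}$ at each crossing of $e$. So it preserves $\nu$ if $\nu(\gamma)=1$, and otherwise it changes the label of every loop crossing $e$ once. If $\pi_1(A\setminus e)\to\pi$ is onto, such a loop can be given any label. When $e$ is merely null, the same statements hold with $\mu$ in place of $\nu$.

### 2.3. Quoted results

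**(Q1)** (Lefschetz, Zariski; see [Vo, Ch. 2–3].) The group $\Gamma$ is generated by the twists about vanishing cycles and is transitive on $\Delta$. If $V$ is a nonempty Zariski open subset of a projective space and $\ell$ is a general line, then $\pi_1(\ell\cap V)\to\pi_1V$ is onto.

**(Q2)** (Portilla Cuadrado–Salter [PS, Theorems A, B].) Let $F$ be the Milnor fibre of an isolated plane curve singularity not of type $A$ or $D$, and suppose $F$ has genus at least 5. Then the geometric monodromy group is the stabilizer $\mathrm{Mod}(F)[\xi]$ of the Hamiltonian framing up to homotopy relative to $\partial F$. A nonseparating curve is a vanishing cycle of the singularity if and only if its $\xi$-winding number is $0$.

**(Q3)** (Putman [Pu2].) In a compact surface of genus at least $2k+1$, any two $k$-pieces are joined, up to isotopy, by a sequence of $k$-pieces in which consecutive terms are disjoint. The same holds for $k$-pieces *tethered* by an arc to a fixed interval in the boundary.

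**(Q4)** (Nori [No, Lemma 1.5].) Let $P\to Z$ be a smooth surjective morphism of smooth connected varieties with connected fibres. For general $y\in Z$, the sequence $\pi_1P_y\to\pi_1P\to\pi_1Z\to1$ is exact.

## 3. A pencil of large singularities

Fix $x\in X$, local coordinates $u,v$ at $x$, and a section trivializing $L$ near $x$. Choose sections $s_0,s_1$ with 5-jets $u^4+uv^4$ and $u^5+v^5$, and let $\ell\subset|L|$ be the line they span. Every member of $\ell$ is semi-quasihomogeneous at $x$, with principal part
$$u^4+uv^4,\qquad u^5+v^5,\qquad\text{or}\qquad \lambda_0u^4+\lambda_1v^5\quad(\lambda_0\lambda_1\ne0).$$
These singularities have Milnor numbers $13,16,12$ and have $2,5,1$ branches respectively. So all have Milnor fibres of genus 6. All have multiplicity at least 4, so (Q2) applies.

For $t\in\ell$ choose a round Milnor ball $\mathbb B_t$ centred at $x$. Choose a small open ball $W_t\subset|L|$ about $t$ whose members are smooth along, and transverse to, $\partial\mathbb B_t$. Keep finitely many $t$ such that the $W_t$ cover $\ell$, including one for which the singularity has one branch.

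For $s\in W_t\cap\mathcal U$, call the Milnor fibre $F=C_s\cap\mathbb B_t$ a *core* of $C_s$. Cores are null, and the cores of a given curve are nested.

**Lemma 2.** *If $F$ is a core, then $\Gamma$ contains the image of $\mathrm{Mod}(F)[\xi]$, and $\Delta$ contains every nonseparating curve of $F$ of $\xi$-winding number $0$.*

*Proof.* Since $W_t\cap\mathcal U$ is connected, it suffices to treat one of its points. Take a general $s$ near $t$ and a general $s_\infty$ with no zero on $\mathbb B_t$. They span a Lefschetz pencil, and $s/s_\infty$ is a Morsification of $t/s_\infty$ on $\mathbb B_t$. The curves of a distinguished basis of this Morsification therefore belong to $\Delta$. Their twists generate the geometric monodromy group of the singularity, and their translates under this group are its vanishing cycles. Apply (Q2). ∎

Let $\mathcal Q$ be the graph of isotopy classes of null 2-pieces, with edges joining disjoint pieces.

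**Lemma 3.** *The 2-pieces contained in cores lie in one component $\mathcal Q_0$ of $\mathcal Q$, and $\Gamma$ preserves $\mathcal Q_0$.*

*Proof.* The first claim is (Q3) applied to the largest core. It gives a locally constant choice of component over $W\cap\mathcal U$, where $W=\bigcup W_t$. The open set $W$ contains $\ell$, so it contains a general line. By (Q1), $\pi_1(W\cap\mathcal U)\to\pi_1\mathcal U$ is onto. ∎

## 4. The push theorem

All our statements are invariant under parallel transport in $\mathcal U$, so we may choose $C$ freely.

**Theorem 4.** *For a suitable $C$ there are a core $F$, a nonseparating curve $e_*$ of $F$ of $\xi$-winding number $\pm1$, and a side of $e_*$ to cap, such that*
$$\mathrm{Push}(\gamma)\in\Gamma\quad\text{for all }\gamma\in\ker\big(\nu:\pi_1UC_{e_*}\to G\big).$$

### 4.1. Curves with a triple point

Let $\sigma:X'\to X$ be the blow-up at $x$, with exceptional curve $E$, and put $L'=\sigma^*L(-3E)$. Then $|L'|\subset|L|$ is the system of curves of multiplicity at least 3 at $x$. The bundle $L'$ is very ample, because separating a length two subscheme of $X'$ only involves sections of $L$ modulo $\mathfrak m_x^3\mathfrak m_y\mathfrak m_{y'}$, $\mathfrak m_x^4\mathfrak m_y$ or $\mathfrak m_x^5$.

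Let $I\subset|L'|\times X'$ be the universal divisor. It is a projective bundle over $X'$. Consider pairs $(s,y)\in I$ such that $y\notin E$ and $C_s$ has an ordinary triple point at $x$. Among these, let

* $\mathcal C$ be the set of pairs for which $\Sigma_s=C_s\setminus\{x\}$ is smooth;
* $\mathcal D$ be the set of pairs for which $\Sigma_s$ has a node at $y$ and no other singularity.

The set $\mathcal C$ is Zariski open in $I$, and it surjects onto $X\setminus\{x\}$ by Bertini's theorem. The pairs $(s,y)\in I$ whose divisor is singular at $y$ form a projective bundle over $X'$, in which $\mathcal D$ is Zariski open. It is nonempty: by jet ampleness a general such divisor has a node at $y$ and is transverse to $E$, and by biduality it has no other singular point. Hence $\mathcal D$ is connected and $\pi_1\mathcal D\to\pi$ is onto.

On $\mathcal C$ we have local systems of groups
$$\Pi(s,y)=\pi_1(U\Sigma_s,y),\qquad N(s,y)=\ker\big(\Pi(s,y)\to G\big).$$
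The choice of a unit vector at $y$ is immaterial, because $z$ is central. Suppose $(s,y)$ is close to $\mathcal D$ and $y$ lies on the small vanishing cycle $\delta$. We then call $\hat\delta\in N(s,y)$ a *small loop*.

**Lemma 5.** *$N$ is normally generated by the tangent lifts of the vanishing cycles of degenerations to $\mathcal D$.*

*Proof.* Choose $s_\infty\in H^0(L\otimes\mathfrak m_x^4)$ with zero set smooth away from $x$, and then a general $s\in H^0(L')$. As $L'$ is very ample, $s/s_\infty$ is a Morse function on $X\setminus C_{s_\infty}$ with distinct critical values. Moreover, away from $x$, the curve $C_s$ is transverse to $C_{s_\infty}$ and meets each of its components. Put
$$Z^\circ=\{(y,\lambda)\in(X\setminus\{x\})\times\mathbb C:\ s(y)=\lambda s_\infty(y)\}.$$
All the curves $s-\lambda s_\infty$ have an ordinary triple point at $x$ with the same tangents. So $Z^\circ\to\mathbb C$ is a Lefschetz fibration with fibre $\Sigma_s$, locally trivial near the three punctures. Up to homotopy, $Z^\circ$ is $\Sigma_s$ with thimbles attached.

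Pull $Y$ back to $Z^\circ$. The tangent lift of a vanishing cycle extends over its thimble, by the local model of a node. Hence $\pi_1(Y|_{Z^\circ})$ is the quotient of $\Pi$ by the normal closure of these lifts.

Let $Z$ be the blow-up of $X\setminus\{x\}$ at the base points of the pencil, so that $\pi_1(Y|_Z)=G$. Then $Z\setminus Z^\circ$ is the proper transform of $C_{s_\infty}\setminus\{x\}$. A meridian of any of its components bounds a disc in the affine part of an exceptional curve, and $Y$ is constant along that curve. So the meridians are already trivial in $Y|_{Z^\circ}$, and $\pi_1(Y|_{Z^\circ})=G$. ∎

Let $H$ be the kernel of the map $\pi_1\mathcal C\to\pi$ induced by $(s,y)\mapsto y$.

**Lemma 6.** *$N$ is generated, as a subgroup, by the $H$-orbit of any small loop.*

*Proof.* A path in $\mathcal D$ can be displaced to a path in $\mathcal C$ along which $y$ stays on the small vanishing cycle. Transport along it takes small loops to small loops. Since $\mathcal D$ is connected, all small loops are related by transport, up to inversion.

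Any conjugate of the tangent lift of a vanishing cycle can be transported to a small loop: slide $y$ along the conjugating path, then follow the degeneration. By Lemma 5, the $\pi_1\mathcal C$-orbit of a small loop $\hat\delta$ therefore generates $N$.

Finally, since $\pi_1\mathcal D\to\pi$ is onto, the stabilizer of $\{\hat\delta^{\pm1}\}$ in $\pi_1\mathcal C$ surjects onto $\pi$. So this pair has the same orbit under $H$ as under $\pi_1\mathcal C$. ∎

Members of $\ell$ have multiplicity at least 4 at $x$, so $\ell\times E\subset I$. Let $\mathcal W$ be the component containing $\ell\times E$ of the open set
$$\{(s,y)\in I:\ s\in W_t\text{ and }\sigma(y)\in\operatorname{int}\mathbb B_t\text{ for some }t\}.$$
The set $\mathcal W\cap\mathcal C$ is connected, being the complement of a proper analytic subset of $\mathcal W$.

**Lemma 7.** *The image of $\pi_1(\mathcal W\cap\mathcal C)$ in $\pi_1\mathcal C$ contains $H$, and $\mathcal W$ meets $\mathcal D$.*

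*Proof.* Take a general $y$ very close to $E$. The hyperplane of divisors through $y$ is close to a hyperplane containing $\ell$. It therefore contains a general line $\ell'$ with $\ell'\times\{y\}\subset\mathcal W$. By (Q1), loops in this line generate the fundamental group of the fibre of $\mathcal C$ over $y$. By (Q4) they generate $H$.

A member of $\ell$, viewed as a divisor on $X'$, properly contains $E$ and is singular at some point of $E$. This gives a point of $\ell\times E$ in the closure of $\mathcal D$. ∎

### 4.2. A local system of pushes

Let $(s,y)\in\mathcal W\cap\mathcal C$, and let $C$ be a smooth member of $|L|$ very close to $s$. Then $C=S\cup\Sigma$, where $S$ is the Milnor fibre of the triple point and $\Sigma$ is identified with $\Sigma_s$ minus small neighbourhoods of its punctures. Some core $F$ contains $S$ and $y$.

The surface $S$ is a smooth plane cubic minus three discs at infinity. Its framing $\xi$ is dual to the nowhere vanishing holomorphic form on the cubic, so it extends over these discs. Thus each of the three circles $e\subset\partial S$ is a unit curve. We cap the side that belongs to $S$.

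The surface $F\setminus S$ is connected. Otherwise $C_s\cap\mathbb B_t$ would be a union of two curves meeting only at $x$, with intersection number 2. Their boundaries would split the link of $t$ into two nonempty sublinks with linking number 2. But $t$ has multiplicity at least 4, so any such linking number is at least 3.

Hence $e$ is nonseparating in $F$, and $\xi$ extends to the connected surface $F_e$. Put
$$K_e=\mathrm{Push}^{-1}(\Gamma)\le\pi_1UC_e .$$
For $w\in\pi_1F_e$, the push along $\xi_*w$ keeps the cap parallel to $\xi$. Pulling $\xi$ back by the dragging isotopy shows that this push lies in $\mathrm{Mod}(F)[\xi]$. By Lemma 2,
$$\xi_*\pi_1F_e\subset K_e. \tag{1}$$
So $K_e$ is normalized by $\pi_1UF_e=\xi_*\pi_1F_e\times\langle z\rangle$. We may therefore base $K_e$ at any point of $F_e$, using any path in $F_e$. The result does not depend on the path. Since cores are nested, it does not depend on the core either. Define
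$$K(s,y)=\{\gamma\in\Pi(s,y):\ \text{the image of }\gamma\text{ lies in }K_e\text{ for all three }e\}.$$

The smooth curves in a small ball about $s$ in $|L|$ form a connected set. Over it, $\Sigma$ forms a trivial family, and parallel transport preserves $S$, $F$ and $\Gamma$. Hence $K(s,y)$ is independent of the smoothing and is locally constant on $\mathcal W\cap\mathcal C$. By Lemma 7 it is $H$-invariant.

Near a point of $\mathcal W\cap\mathcal D$, the small vanishing cycle $\delta$ lies in $F\setminus S$ and $\hat\delta=\xi_*\delta$. So $K$ contains a small loop, by (1). Lemma 6 now gives
$$N\subset K\quad\text{at every point of }\mathcal W\cap\mathcal C. \tag{2}$$

### 4.3. Proof of Theorem 4

Choose $s$ so that the core $F$ has connected boundary. Let $e=e_*$ be a circle of $\partial S$, and let $A$ be the closure of $C\setminus F$. Move $y$ within $F\setminus S$ to $\partial F$. Consider the subgroup
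$$J=\{w\in\pi_1(F_e,y):\ \eta\,(\xi_*w)\,\eta^{-1}\in K_e\ \text{ for all }\eta\in\pi_1(UA,y)\}.$$
By (2), $J$ contains the image of $\pi_1(F\setminus S)$.

Let $c\subset F_e$ be a curve of $\xi$-winding number $0$. Isotope it off the cap and off an arc from the cap to $y$. Then $T_c\in\Gamma$ by Lemma 2, so $T_c$ preserves $K_e$ by (P1). It also fixes $\pi_1UA$ and commutes with $\xi_*$. Hence $T_c(J)=J$.

We claim that $J=\pi_1F_e$. Let $e'$ be another circle of $\partial S$, and let $\tau$ be an arc in $F\setminus S$ from $y$ to $e'$. Let $w\in J$ be the loop that follows $\tau$, goes around $e'$, and returns. For a curve $c\subset F_e$ dual to $e'$ and disjoint from $\tau$, let $\bar c$ be the loop $c$ joined to $y$ along $w$.

If $c$ has $\xi$-winding number $0$, then $T_c(w)=\bar c^{\pm1}w$, so $\bar c\in J$. Any other such $c$ can be given $\xi$-winding number $0$ by twisting about a copy of $e'$ pushed into $S$. This changes $\bar c$ by a power of $w$. So every $\bar c$ lies in $J$.

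Now cut $F_e$ along $e'\cup\tau$, and fix a simple arc $\alpha$ between the two sides of $e'$. The fundamental group of the cut surface has a basis of simple loops $\beta_i$ that meet $\alpha$ only at its initial point. For each $i$, one of $\beta_i^{\pm1}\alpha$ is homotopic to a simple arc. It follows that $w$ and the loops $\bar c$ generate $\pi_1F_e$, which proves the claim.

The group $\pi_1UC_e$ is generated by $\pi_1UA$ and $\xi_*\pi_1F_e$. By the claim, $K_e$ contains the normal closure of the second subgroup. Any $\gamma\in\ker\nu$ is the product of an element of this normal closure and an element of $\pi_1UA\cap\ker\nu$. The latter lies in $K_e$ by (2). ∎

## 5. Proof of Theorem A

Let $\mathcal E=\Gamma\cdot e_*$.

**Step 1: duals of $e_*$.** Twisting a dual of $e_*$ about $e_*$ gives a dual $b_0\subset F$ of $\xi$-winding number $0$. By Lemma 2, $b_0\in\Delta$. Let $b$ be any null dual of $e_*$ in $C$. By (P2) and (P3), $b=\mathrm{Push}(\gamma)b_0$ with $\nu(\gamma)\in\langle z\rangle$, and $\nu(\gamma)=1$ if $b$ is admissible. Theorem 4 and (P1) give two conclusions.

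(i) Every null dual of $e_*$ is a $\Gamma$-translate of some $T_{e_*}^kb_0$, which is a nonseparating curve of $F$.

(ii) Every admissible dual of $e_*$, and hence of any curve in $\mathcal E$, lies in $\Delta$.

**Step 2: unit curves.** By (ii) and Lemma 1(d), a unit curve dual to a curve of $\mathcal E$ lies in $\mathcal E$.

Let $e,e'$ be nonseparating unit curves in disjoint null 2-pieces. By Lemma 1(c) and (a), they have a common dual that is a unit curve. So $e\in\mathcal E$ implies $e'\in\mathcal E$.

Every vertex of $\mathcal Q_0$ has a neighbour, and contains a nonseparating unit curve by Lemma 1(b). Some vertex contains $e_*$ as a nonseparating curve. By induction along paths, every nonseparating unit curve in every vertex of $\mathcal Q_0$ lies in $\mathcal E$.

**Step 3: admissible curves.** Let $c$ be a nonseparating admissible curve in a vertex of $\mathcal Q_0$. Choose a nonseparating unit curve $e$ in a neighbouring vertex, and a common null dual $b$ of $c$ and $e$. After twisting about $e$, we may assume that $b$ is a unit curve. Then $b\in\mathcal E$ by Step 2, and $c\in\Delta$ by (ii).

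**Step 4: the component.** Let $\Gamma^+$ be generated by $\Gamma$ and $\mathrm{Mod}(F)$. Since $F$ is null, $\Gamma^+$ preserves $\ker\mu$ and so acts on $\mathcal N$ and $\mathcal Q$. It preserves $\mathcal Q_0$ by Lemma 3.

The orbit $\mathcal O=\Gamma^+e_*$ contains all nonseparating curves of $F$. It therefore contains $\Delta=\Gamma b_0$ and, by (i), all neighbours of $e_*$ in $\mathcal N$. So $\mathcal O$ is a union of components of $\mathcal N$.

Each member of $\mathcal O$ is a nonseparating curve in a vertex of $\mathcal Q_0$. By Lemma 1(c), all such curves lie in one component of $\mathcal N$. Thus $\mathcal O$ is a single component $\mathcal N_0$. Its admissible members are vanishing cycles by Step 3, and all vanishing cycles are admissible. ∎

## 6. Proof of Theorem B

**Lemma 8.** *If $\pi$ is virtually polycyclic, then $h(\pi)<\infty$. If $\pi$ has a subnormal series with $d$ cyclic factors, then $h(\pi)\le d+1$.*

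*Proof.* A homomorphism from the fundamental group of a $k$-piece to a cyclic group lifts to $\mathbb Z$. The lift is a multiple of the intersection number with a nonseparating curve, so it vanishes on a $(k-1)$-piece. Iterating proves the second statement.

For $|\pi|=n$ we use the pigeonhole argument of Dunfield–Thurston [DT]. Arrange $n$ pieces around a base point, and choose a simple nonseparating loop $x_i$ in each, coherently oriented. Each product $x_ix_{i+1}\cdots x_j$ is represented by a nonseparating curve, and one of these products maps to $1$. So an $n$-piece contains a nonseparating curve in the kernel. Now take $n$ such $n$-pieces, with kernel curves $a_i$, and repeat the argument with $x_i$ dual to $a_i$. This gives two dual curves in the kernel, so $h\le n^2$.

Finally, for a normal subgroup $\pi'$ we have $h(\pi)\le h(\pi')h(\pi/\pi')$. Indeed, a piece of that genus contains $h(\pi')$ disjoint tori that are trivial in $\pi/\pi'$, and their band sum maps to $\pi'$. ∎

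*Proof of Theorem B.* Given two null tori, choose an $h$-piece disjoint from each. Join these pieces by a chain as in (Q3), and choose a null torus in every term. This joins the two given tori by a chain of consecutively disjoint null tori. By Lemma 1(c), all edges of $\mathcal N$ lie in one component. So $\mathcal N_0$ consists of exactly those null curves that have a null dual.

If $c$ has a null dual $b$, then $\pi_1(C\setminus c)\to\pi$ is onto, because $\pi_1C$ is generated by $\pi_1(C\setminus c)$ and $b$. The converse follows from (P3). Now apply Theorem A. ∎

Suppose $X$ has Kodaira dimension zero. Then $\pi$ is trivial, $\mathbb Z/2$, or an extension of $\mathbb Z^2$ by $\mathbb Z^2$, so $h\le5$. Also $K_X\cdot L\ge0$, and $L^2\ge25$ because $\sigma^*L(-5E)$ is globally generated. Hence $g\ge14$ and Theorem B applies.

## 7. Proof of Theorem C

As in Whitehead's lemma in algebraic $K$-theory, we show that two elements of $M$ can be given disjoint supports modulo $\Gamma$.

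Let $A\subset C$ be a subsurface with a chosen interval in its boundary. A *lasso* consists of a unit curve $e\subset A$, a side of $e$ to cap as in §2.2, and an arc from the interval to the uncapped side, otherwise disjoint from $e$. We require that $e$ have a null dual in $A$ disjoint from the arc. Thus a lasso lies in a tethered null torus.

**Lemma 9.** *If $A$ has genus at least $4h+1$, the group generated by twists about vanishing cycles in $A$ is transitive on isotopy classes of lassos.*

*Proof.* Record a lasso by the proper arc $w$ that follows the tether, runs around $e$, and returns. Orient $w$ from its left end to its right end. The condition on the capped side says that $\phi(e)$, for this orientation, has one fixed value.

First suppose that two lassos have disjoint arcs $w,w'$ with alternating ends. Join the two left ends and the two right ends along the interval. This produces the curve $c$ of Lemma 1(d), which is a vanishing cycle by Theorem B. It crosses $w$ once, and $T_c^{\pm1}(w)=w'$. So the two lassos are equivalent.

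Next suppose that the lassos lie in disjoint tethered null tori. Inside the null 2-piece formed by these tori and the interval, choose an arc $w''$ disjoint from $w\cup w'$, starting between the ends of $w$ and finishing between the ends of $w'$. We may take it to cross $e$ once. After twisting about $e$, it is the arc of a lasso. Its ends alternate with those of both $w$ and $w'$, so the lassos are again equivalent.

By the definition of $h$ and Lemma 1(b), every tethered $2h$-piece contains a lasso. Given two lassos, choose a tethered $2h$-piece disjoint from the torus of each, and join these by a chain as in (Q3). The previous case finishes the proof. ∎

Taking $A$ to be $C$ minus a disc shows that **Theorem 4 holds for every unit curve with a null dual**, and for any side allowed in §2.2.

For a piece $B\subset C$, let $M(B)\le\mathrm{Mod}(B)$ consist of the classes $f$ with $\nu f_*=\nu$, for a base point on $\partial B$.

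**Lemma 10.** *If $B$ has genus at least $4h+1$ and $\pi_1B\to\pi$ is onto, then $M=\Gamma\cdot M(B)$.*

*Proof.* Build the complement of $B$ from a disc by attaching bands one at a time, and put the base point in the disc. Since $\nu$ is onto, any element of $M$ has a representative $f$ that is the identity on the disc and satisfies $\nu f_*=\nu$.

Suppose that $\nu f_*=\nu$ and that $f$ is the identity on the part $P$ built so far. Let $\alpha$ be the core of the next band, and let $A$ be the closure of $C\setminus P$. We modify $f$ by elements of $\Gamma$ that are supported in $A$ and preserve $\nu$, so that it also fixes $\alpha$. The lemma then follows by induction.

Choose a unit curve $e_0\subset B$ with a null dual in $B$. Then $\pi_1(B\setminus e_0)\to\pi$ is onto. Since $A\setminus(\alpha\cup e_0)$ is connected, some curve $e\subset A$ crosses each of $\alpha$ and $e_0$ once. By (P3), applied to $e_0$ in $B$, we can arrange that $e$ is a unit curve.

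The curve $e$ cuts $\alpha$ into an arc $\alpha_1$ on its uncapped side and an arc $\alpha_2$ on its capped side. The pair $(e,\alpha_1)$ is a lasso, with null dual $e_0$, and so is its image under $f$. By Lemma 9 we may assume that $f$ is the identity near $e\cup\alpha_1$.

By (P2), some $\mathrm{Push}(\gamma)$ supported in $A\setminus(e\cup\alpha_1)$ takes $f(\alpha_2)$ to $\alpha_2$. Close $\alpha$ up to a loop through $P$. Both $f$ and $\mathrm{Push}(\gamma)f$ preserve the label of its tangent lift, so $\nu(\gamma)=1$ by (P3). Thus $\mathrm{Push}(\gamma)$ lies in $\Gamma$ and preserves $\nu$, and $\mathrm{Push}(\gamma)f$ fixes $\alpha$. ∎

*Proof of Theorem C.* Let $\pi$ have $d$ generators, and assume $g\ge2dh+8h+2$. Choose $2d$ disjoint null tori, spanned by dual pairs $(a_i,b_i)$ and tethered to a base point. Their complement surjects onto $\pi$. For each $i$, push one side of $a_i$ through this complement. By (P3), we can arrange that the images under $\mu$ of the resulting loops $b_i$ run twice through a generating set.

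Join each set of $d$ tori along its tethers, and add $4h+1$ further handles to each. We obtain disjoint pieces $B,B'$ of genus $d+4h+1$, both satisfying the hypotheses of Lemma 10.

By Theorem B, $M$ preserves $\Delta$, so $\Gamma$ is normal in $M$. The groups $M(B)$ and $M(B')$ commute, and each surjects onto $M/\Gamma$. Hence $M/\Gamma$ is abelian. The twists about vanishing cycles generate $\Gamma$ and are conjugate in it, so $\Gamma=\langle[M,M],T_\delta\rangle$ for any $\delta\in\Delta$. ∎

## 8. Proof of Theorem D

**Infinite $\pi$.** Let $a$ be a null curve with a null dual, so that $\pi_1(C\setminus a)\to\pi$ is onto. Push one side of $a$. By (P3), the homomorphisms $\mu\circ\mathrm{Push}(\gamma)_*$ agree with $\mu$ on $\pi_1(C\setminus a)$ and take every value on a loop dual to $a$. Since they agree on a subgroup that maps onto $\pi$, two of them are conjugate only if they are equal. So the conjugacy class of $\mu$ has infinite orbit under $\mathrm{Mod}(C)$. As $\Gamma$ fixes this class, it has infinite index.

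**Finite $\pi$.** We use two more known results.

**(Q5)** (Putman [Pu1], Bridson [Br].) For $g\ge3$, every homomorphism to $\mathbb Q$ from a finite-index subgroup of $\mathrm{Mod}(C)$ vanishes on the powers of Dehn twists in that subgroup, and hence on its multitwists.

**(Q6)** (Galatius–Randal-Williams [GRW, Theorem 1.5], in dimension two.) Let $B$ be a piece with a spin structure and a surjection $\rho:\pi_1B\to\bar G$ onto a finite group, based on $\partial B$. Form $A_k$ by adding $k$ tori, on each of which $\rho$ is trivial and two dual curves have odd winding number. Let $\Lambda_k\le\mathrm{Mod}(A_k)$ be the stabilizer of $\rho$ and the spin structure. Then
$$\operatorname{colim}_kH_*(\Lambda_k)\cong H_*(\Omega_0^\infty MT\theta),\qquad \theta:B\mathrm{Spin}(2)\times B\bar G\to BO(2).$$

By the Thom isomorphism,
$$\operatorname{colim}_kH_1(\Lambda_k;\mathbb Q)\cong H_3(B\mathrm{Spin}(2)\times B\bar G;\mathbb Q)=0 .$$
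Since $\Lambda_0$ is finitely generated, there is a $k$ such that
$$H_1(\Lambda_0;\mathbb Q)\to H_1(\Lambda_k;\mathbb Q)\ \text{ is zero.} \tag{3}$$
For $B$ of genus $d+4h+1$ and $|\bar G|\le2|\pi|$, there are only finitely many such data. So we can fix one $k$, depending only on $|\pi|$, that works for all of them.

As $\pi$ is finite, $\pi_2X$ spans $H_2(X;\mathbb Q)$. Since $(K_X\otimes L)\cdot C=2g-2\ne0$, we get $r\ne0$. Thus $G$ is finite, and $M$ has finite index in $\mathrm{Mod}(C)$. In particular $M$ is finitely generated. By Theorem C, it suffices to show that every homomorphism $\chi:M\to\mathbb Q$ is zero. By (Q5), $\chi$ kills $\Gamma$. By Lemma 10, it remains to show that $\chi$ kills $M(B)$, where $B$ is the piece constructed in §7.

For large $g$, the complement of $B$ contains $k$ null 2-pieces and a null torus $R$, all disjoint. Frame the 2-pieces as in §2.1. By Lemma 1, each contains a torus spanned by two curves of winding number $\pm1$. Let $A$ be the band sum of $B$ with these $k$ tori, and extend their framings to a framing $\xi$ of $A$. Use the spin structure $\xi\bmod2$ and the homomorphism
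$$\rho=\nu\xi_*:\pi_1A\to G/\langle z^2\rangle,$$
with $\bar G$ its image. These are data as in (Q6), with $A=A_k$.

Let $A^+$ be the band sum of $A$ and $R$. View it as $A$ with a disc near the boundary replaced by $R$. Then
$$\mathrm{Mod}(A^+\setminus R)=\pi_1UA\rtimes\mathrm{Mod}(A),$$
where the first factor drags $R$ around $A$. Let $\tilde\Lambda$ be the subgroup of $\pi_1UA\rtimes\Lambda_k$ that preserves $\nu$. It maps to $M$, so $\chi$ is defined on it.

*The projection $\tilde\Lambda\to\Lambda_k$ is onto.* An element of $\Lambda_k$ preserves $\nu$ modulo the central subgroup $\langle z^2\rangle$. So it multiplies $\nu$ by $z^{2\omega}$ for some $\omega\in H^1(A;\mathbb Z)$. Dragging the null torus $R$ across a curve multiplies the label of that curve by $z^{\pm2}$, because $\partial R$ has winding number $-1$ while the boundary of a disc has winding number $1$. Hence dragging $R$ along $\gamma$ multiplies $\nu$ by $z^{\pm2\langle\gamma,\cdot\rangle}$. The intersection form of $A$ is unimodular, so a suitable $\gamma$ cancels $\omega$.

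*The homomorphism $\chi$ vanishes on the kernel of this projection.* The kernel consists of those $\gamma$ whose class in $H_1(A;\mathbb Z)$ is divisible by $r'=r/\gcd(2,r)$. Choose a free basis $x_i$ of $\pi_1A$ consisting of simple loops that pairwise cross once, at the base point. The kernel is generated by $z$ and by lifts of conjugates of the elements $x_i^{r'}$ and $[x_i,x_j]$. All these elements are powers of simple loops. The corresponding mapping classes are therefore multitwists, and (Q5) applies.

So $\chi$ descends to a homomorphism $\Lambda_k\to\mathbb Q$, which agrees with $\chi$ on $M(B)\cap\Lambda_0$. By (3) it vanishes there. This subgroup has finite index in $M(B)$, so $\chi$ vanishes on $M(B)$. ∎
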